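\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Pc}{{\cal P}}
\newcommand{\Ki}{{\cal K}}
\newcommand{\Ni}{{\cal N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\di}{\mathrm{d}}
\newcommand{\ov}{\overline}
\newcommand{\av}{\mathop{\rm av}\nolimits}
\newcommand{\qed}{\nopagebreak\hspace*{\fill}\rule{1ex}{1.4ex}\par\medskip}
\newcommand{\pf}[1]{\par\noindent{\bf Proof#1}\ }

\title{The contact process seen from a fixed site:\\
local equilibrium and invariant laws without homogeneity}
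\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
A classical theorem of Harris describes the long-time behavior of a contact process started in a translation invariant law. We remove the assumption of translation invariance for all irreducible finite range contact processes on $\Z^d$, symmetric or not, in every dimension. Uniformly in the initial state, the local law at a late time is close to a mixture of the empty state and the upper invariant law. Hence these mixtures are the only invariant laws, also when a drift destroys complete convergence. It also follows that infection times are not tight in any dimension. Moreover, a process that survives, seen from a fixed site that is conditioned to be infected at a fixed late time, is in equilibrium unless the conditioning event is exponentially unlikely. All this is derived from a strong ratio limit theorem for connection probabilities.
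\end{abstract}

\section{Introduction and main results}

\subsection{Contact processes on the integer lattice}

We study what a contact process looks like near a given site at a late time, when nothing is known about its initial state and the infection may have a preferred direction.

Fix $d\geq1$, a recovery rate $\de>0$, and infection rates $a:\Z^d\to[0,\infty)$. An infected site $x$ infects $x+y$ at rate $a(y)$ and recovers at rate $\de$. Our standing assumption is that
\begin{equation}\label{assum}
\{y:a(y)>0\}\mbox{ is finite and generates $\Z^d$ as a semigroup.}
\end{equation}
We write $|x|$ for the supremum norm and put $\La_r:=\{x\in\Z^d:|x|\leq r\}$. The space $\Pc$ of subsets of $\Z^d$ carries the product topology. The finite and the nonempty sets form the subspaces $\Pc_{\rm fin}$ and $\Pc_+$.

We use the graphical representation $\omega$ of \cite{Har78}, which consists of Poisson recovery symbols and infection arrows in $\Z^d\times\R$. A {\em path} moves forward in time, may jump along arrows, and meets no recovery symbol. The existence of a path is denoted by $\leadsto$. A path is {\em inside} $\De\subset\Z^d$ if it visits only sites of $\De$. The process started in $B$ is $\eta^B_t:=\{x:B\times\{0\}\leadsto(x,t)\}$. Put
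\begin{equation}
q_t(C,D):=P\big[C\times\{0\}\leadsto D\times\{t\}\big],\qquad p_t(x):=q_t(\{0\},\{x\}).
\end{equation}
By (\ref{assum}), $p_t(x)>0$ for all $x$ and $t>0$. Reversing both space and time preserves the law of $\omega$, which gives the duality relation
\begin{equation}\label{dual}
q_t(C,D)=q_t(-D,-C).
\end{equation}
Let $\rho(A):=P[\eta^A_t\neq\emptyset\ \forall t\geq0]$. The process {\em survives} if $\rho(\{0\})>0$. The {\em upper invariant law} $\ov\nu$ is the limit law of $\eta^{\Z^d}_t$. If $\ov\eta$ has law $\ov\nu$, then by (\ref{dual}),
\begin{equation}\label{nuchar}
P[\ov\eta\cap A\neq\emptyset]=\rho(-A)\qquad(A\in\Pc_{\rm fin}).
\end{equation}

\subsection{Long-time behavior}

Harris \cite{Har76} showed that the process started in a {\em homogeneous} (translation invariant) law converges to a mixture of $\ov\nu$ and the point mass $\de_\emptyset$. His proof combines duality with the fact that a finite population either dies out or grows without bounds. This principle is the common theme of Swart's thesis \cite{Swa07}.

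Less is known about other initial states. For the symmetric nearest-neighbor process, Bezuidenhout and Grimmett \cite{BG90} proved complete convergence: for each fixed $B$, the law of $\eta^B_t$ tends to $\rho(B)\ov\nu+(1-\rho(B))\de_\emptyset$. This determines all invariant laws. It gives no information about sites that lie near the front of the infection.

For asymmetric rates, complete convergence can fail. If the rate in one direction is large and all other rates are small enough, then a finite infection survives with positive probability but leaves every bounded region. The block construction, which was extended to such processes by Bezuidenhout and Gray \cite{BG94}, then controls only a moving region. It does not exclude an invariant law that describes a front standing still. For nearest-neighbor processes on $\Z$, such laws are excluded by a theorem of Liggett \cite{Lig78}; see \cite{Sch86} for a detailed study of this case. For $d\geq2$ and a strong drift, one expects that the speed of a flat front changes sign as its normal turns, so there are natural candidates. Nonhomogeneous invariant laws do exist for the stochastic Ising model in $d\geq3$ \cite{Dob72}, for asymmetric exclusion processes on $\Z^d$ \cite{BL05}, and for the contact process on trees \cite[Section~I.4]{Lig99}.

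A related question is raised in \cite[Chapter~4]{Swa07}, published as \cite{Swa09}. There it is proved that a surviving process of subexponential growth, seen from a randomly chosen infected site at a random late time, looks like $\ov\nu$ conditioned on the origin being infected. Section~4.1.5 of \cite{Swa07} points out that the method does not apply to a fixed site, and asks in Problem~1 for a version at deterministic times.

\subsection{Results}

For $B\subset\Z^d$, set
\begin{equation}
\alpha_t(B):=\frac{P[0\in\eta^B_t]}{P[0\in\eta^{\Z^d}_t]}\in[0,1].
\end{equation}
Our main result is the following.

\begin{theorem}{\bf(Uniform local equilibrium)}\label{T:main}
For each $A\in\Pc_{\rm fin}$,
\begin{equation}
\lim_{t\to\infty}\ \sup_{B\subset\Z^d}\Big|P\big[\eta^B_t\cap A\neq\emptyset\big]-\alpha_t(B)\,P\big[\ov\eta\cap A\neq\emptyset\big]\Big|=0.
\end{equation}
\end{theorem}
By inclusion-exclusion, this says that on every finite set of sites, the law of $\eta^B_t$ is asymptotically $\alpha_t(B)\ov\nu+(1-\alpha_t(B))\de_\emptyset$. Since $B$ is arbitrary, the statement is also uniform in the location of that set.

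An {\em entrance law} is a family $(\nu_t)_{t\in\R}$ of probability laws on $\Pc$ such that the process started in $\nu_s$ has law $\nu_t$ after time $t-s$, for all $s\leq t$.

\begin{corollary}{\bf(Invariant laws)}\label{C:inv}
Every invariant law is a convex combination of $\ov\nu$ and $\de_\emptyset$. Every entrance law is constant in time, and hence of this form.
\end{corollary}

The next theorem also covers sites whose infection is very unlikely.

\begin{theorem}{\bf(The process seen from a fixed infected site)}\label{T:palm}
Assume that the process survives. Let $t_n\to\infty$, $B_n\subset\Z^d$ and $x_n\in\Z^d$ satisfy $t_n^{-1}\log P[x_n\in\eta^{B_n}_{t_n}]\to0$. Then, in the sense of weak convergence,
\begin{equation}
P\big[\eta^{B_n}_{t_n}-x_n\in\cdot\;\big|\;x_n\in\eta^{B_n}_{t_n}\big]\Longrightarrow P\big[\ov\eta\in\cdot\;\big|\;0\in\ov\eta\big].
\end{equation}
\end{theorem}
For a finite nonempty initial state, the sites that are infected with probability less than $t^{-d-1}$ contribute a vanishing part of $E[|\eta_t|]$, by (\ref{speed}) below. Averaging over the other sites, we see that the process seen from a typical infected site converges at deterministic times. For our processes, this is the version of \cite[Theorem~4.3~(a)]{Swa07} asked for in Problem~1.

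Theorem~\ref{T:main} also shows that the front is rough in every dimension. Put $\tau^B(x):=\inf\{t\geq0:x\in\eta^B_t\}$.

\begin{corollary}{\bf(Infection times are not tight)}\label{C:rough}
For each $0<K<\infty$,
\begin{equation}
\lim_{t\to\infty}\ \sup_{B,\,x}P\big[t<\tau^B(x)\leq t+K\big]=0.
\end{equation}
\end{corollary}

These results follow from the next theorem, in which survival is not assumed.

\begin{theorem}{\bf(Strong ratio limit theorem)}\label{T:ratio}
Let $\emptyset\neq A\in\Pc_{\rm fin}$, $B_n\subset\Z^d$ and $t_n\to\infty$ satisfy
\begin{equation}\label{subexp}
\lim_{n\to\infty}t_n^{-1}\log q_{t_n}(A,B_n)=0.
\end{equation}
Then
\begin{equation}
\lim_{n\to\infty}\frac{q_{t_n+s}(A,B_n+z)}{q_{t_n}(A,B_n)}=1\qquad(z\in\Z^d,\ s\in\R).
\end{equation}
\end{theorem}

\subsection{Methods}\label{S:methods}

We first derive the other results from Theorem~\ref{T:ratio}. On finite sets, the process has the generator
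\[
Gf(A):=\sum_{x\in A}\sum_ya(y)\{f(A\cup\{x+y\})-f(A)\}+\de\sum_{x\in A}\{f(A\setminus\{x\})-f(A)\}.
\]
We use the following result, which is \cite[Proposition~4.8]{Swa07}.

\begin{proposition}{\bf(Swart)}\label{P:swart}
Assume that the process survives. Let $f:\Pc_{\rm fin}\to\R$ be translation invariant, monotone, and bounded by a polynomial in $|A|$, with $f(\emptyset)=0$ and $Gf=0$. Then $f$ is a constant multiple of $\rho$.
\end{proposition}

\pf{ of Theorem~\ref{T:palm}} We may take $x_n=0$. Put
\[
f_n(A,s):=\frac{q_{t_n+s}(A,-B_n)}{q_{t_n}(\{0\},-B_n)}\qquad(A\in\Pc_{\rm fin}).
\]
By (\ref{dual}) and Theorem~\ref{T:ratio}, $f_n(\{x\},s)\to1$ for all $x$ and $s$. Hence $f_n(A,0)\leq|A|+o(1)$, and every subsequence has a further subsequence along which $f_n(\,\cdot\,,0)$ converges pointwise to a monotone function $f$ with $f(A)\leq|A|$. For $A\neq\emptyset$ we have $f(A)\geq1$, so Theorem~\ref{T:ratio} applies to $A$ as well. Thus $f$ is translation invariant and $f_n(A,s)\to f(A)$ for all $s$. Now let $n\to\infty$ in the backward equation
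\[
f_n(A,1)-f_n(A,0)=\int_0^1Gf_n(\,\cdot\,,s)(A)\,\di s.
\]
The integrand is a finite sum, and it is bounded because $f_n(\,\cdot\,,s)\leq e^\de f_n(\,\cdot\,,1)$. So $Gf=0$, and Proposition~\ref{P:swart} gives $f=\rho/\rho(\{0\})$. By (\ref{dual}) and (\ref{nuchar}), this means that
\begin{equation}\label{frat}
\frac{P[\eta^{B_n}_{t_n}\cap A\neq\emptyset]}{P[0\in\eta^{B_n}_{t_n}]}\longrightarrow\frac{P[\ov\eta\cap A\neq\emptyset]}{P[0\in\ov\eta]}\qquad(A\in\Pc_{\rm fin}).
\end{equation}
Subtracting (\ref{frat}) for $A$ from (\ref{frat}) for $A\cup\{0\}$, we find that the conditional probability that $A$ is healthy converges to the right limit.\qed

\pf{ of Theorem~\ref{T:main}} If the process dies out, then both terms tend to zero uniformly, by monotonicity. Assume survival, and take any $t_n\to\infty$ and $B_n$. Along a subsequence, $P[0\in\eta^{B_n}_{t_n}]$ converges. If the limit is positive, the claim follows from (\ref{frat}). If it is zero, then $P[x\in\eta^{B_n}_{t_n}]\to0$ for every $x$, since otherwise Theorem~\ref{T:ratio} would be violated along a subsequence. So both terms tend to zero.\qed

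\pf{ of Corollary~\ref{C:inv}} Integrate Theorem~\ref{T:main} with respect to $\nu_s(\di B)$ and let $s\to-\infty$. This shows that each $\nu_t$ is a mixture of $\ov\nu$ and $\de_\emptyset$. Such mixtures are invariant.\qed

\pf{ of Corollary~\ref{C:rough}} We may take $x=0$. Let $A_j$ be the finite random set of all $y$ such that $(y,0)\leadsto\{0\}\times[0,jK]$, constructed in an independent graphical representation. The Markov property at time $t-jK$ gives
\[
P\big[t<\tau^B(0)\leq t+K\big]\leq P\big[\eta^B_{t-jK}\cap A_{j+1}\neq\emptyset\big]-P\big[\eta^B_{t-jK}\cap A_j\neq\emptyset\big].
\]
By Theorem~\ref{T:main} and bounded convergence, the right-hand side is at most $P[\ov\eta\cap A_{j+1}\neq\emptyset]-P[\ov\eta\cap A_j\neq\emptyset]+o(1)$, uniformly in $B$. These differences are summable in $j$, so they tend to zero.\qed

Here is the idea of the proof of Theorem~\ref{T:ratio}. At an intermediate time, consider the sites that have been reached from $A$ and the sites from which $B_n$ can still be reached. If these two sets touch in many places, then a small translation of one of them makes no difference. The dangerous case is that they touch in only a few places during a positive fraction of the time, as one would expect near a sharp front. We isolate this case by weighting with the probability that there is no connection, and we pass to a limit that is stationary in time.

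In the limit, the set of points on connecting paths is finite at each time. As in the principle of extinction versus unbounded growth, it then shrinks to a single point infinitely often. It follows that translating the future relative to the past preserves each ergodic component, and only multiplies it by a constant. This constant must have the form $e^{\ell}$, where $\ell$ is a linear function of the space-time translation.

The last step is to show that $\ell=0$. Otherwise, after normalizing $\ell$, the process reaches the half-space $\{\ell\geq K\}$ with probability at most $e^{-K}$, while short stretches of fast growth achieve almost this rate. Because $\Z^d$ has polynomial growth, such a stretch can be started at so many different times that the bound $e^{-K}$ is violated.

\subsection{Discussion and open problems}

For the nearest-neighbor process on $\Z$, Galves and Presutti \cite{GP87} used the Gaussian fluctuations of the edge to show that the local law near the front is a mixture of $\ov\nu$ and $\de_\emptyset$. To our knowledge, for $d\geq2$, Corollary~\ref{C:inv} is new for asymmetric rates, and the other results are new also for the standard process. In first-passage percolation, divergence of the fluctuations in the plane was proved in \cite{PP94,NP95}; see \cite{ADH17} for a discussion of the problem in higher dimensions.

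Several ingredients of the proof have predecessors. The passage from extremal objects to exponentials follows the pattern of the Choquet--Deny theorem \cite{CD60}. Ratio limit theorems based on local modifications go back to Kesten \cite{Kes63}; see also \cite{HK08}. Translation invariant $\sigma$-finite measures for the contact process were used in \cite{Swa09}, and pairs of such measures for a subcritical process and its dual appear in \cite{SS14}. Weighing the cost of a local speed-up against the number of places where it can occur is also the idea behind Nakajima's result on nonrandom fluctuations \cite{Nak19}.

In (\ref{assum}), `semigroup' cannot be replaced by `group'. Take $d=2$ with large rates to the north and east only, and start with a half-plane $\{x:x_1\geq0\}$ infected. The limit is a nontrivial invariant law that is concentrated on this half-plane. We leave the following open.
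\begin{enumerate}
\item {\bf Problem} Find a rate of convergence in Theorem~\ref{T:main}. Our proof uses compactness and gives none.
\item {\bf Question} Does Theorem~\ref{T:main} hold on groups of intermediate growth? We use commutativity throughout, and Proposition~\ref{P:lin} needs polynomial growth.
\end{enumerate}

\subsection{Outline}

The rest of the paper proves Theorem~\ref{T:ratio}. Section~\ref{S:lin} contains the criterion for $\ell=0$. The stationary limit is constructed in Section~\ref{S:limit} and analyzed in Section~\ref{S:rigid}. In Section~\ref{S:ratio} we return to the original probabilities.

\section{Linear potentials}\label{S:lin}

\subsection{Elementary bounds}

The Markov property gives
\begin{equation}\label{mult}
q_{s+t}(C,D+z)\geq p_s(z)\,q_t(C,D)\quad\mbox{and}\quad p_{s+t}(z)\leq\sum_yp_s(y)p_t(z-y).
\end{equation}
The {\em length} of a path is the sum of the norms of its jumps. Put $a_b:=\sum_ya(y)e^{b|y|}$. If we ignore recoveries and sum $e^{b\cdot{\rm length}}$ over all paths from $(0,0)$ up to time $t$, then the expectation of this sum is $e^{a_bt}$. Hence
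\begin{equation}\label{tail}
\sum_{|x|>r}p_t(x)e^{b|x|}\leq e^{a_{b+1}t-r}\qquad(b,r\geq0),
\end{equation}
and with $v:=a_1+1$,
\begin{equation}\label{speed}
P[\mbox{some path from $(0,0)$ has length $>vt$ by time $t$}]\leq e^{-t},\qquad\sum_{|x|>vt}p_t(x)\leq e^{-t}.
\end{equation}
In particular, $\pi_t:=\sum_xp_t(x)\leq(2vt+1)^d+1$.

\subsection{A criterion for triviality}

\begin{proposition}{\bf(No linear potentials)}\label{P:lin}
Let $\ell(x,n)=\theta\cdot x+\lambda n$ with $\theta\in\R^d$ and $\lambda\in\R$. Assume that for all integers $n\geq1$,
\begin{itemize}
\item[{\rm(i)}] $p_n(x)e^{\ell(x,n)}\leq1$ for all $x$,
\item[{\rm(ii)}] $Z_n(\beta):=\sum_xp_n(x)e^{\beta\ell(x,n)}\geq1$ for all $\beta>0$.
\end{itemize}
Then $\ell=0$.
\end{proposition}

\pf{} First let $\theta=0$. Letting $\beta\to\infty$ and $\beta\to0$ in (ii) gives $\lambda\geq0$ and $\pi_n\geq1$. By (i) and (\ref{speed}), $\pi_n\leq(2vn+1)^de^{-\lambda n}+e^{-n}$, so $\lambda=0$.

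Now suppose that $\theta\neq0$. Since $\ell(x,1)>0$ for some $x$, there is a largest multiple of $\ell$ that satisfies (i). We replace $\ell$ by this multiple, which preserves (ii). By (\ref{tail}), there is a constant $v'$ such that
\begin{equation}\label{far}
\sum_{|x|>v'N}p_n(x)e^{\beta\ell(x,n)}\leq e^{-N}\qquad(1\leq n\leq N,\ 0\leq\beta\leq1).
\end{equation}
Together with (i), this shows that $Z_n(1)$ grows at most polynomially. Write $\eta=\eta^{\{0\}}$, and for integer $n$ and $K>0$ put
\[
H_n:=\max_{x\in\eta_n}\ell(x,n),\qquad\sigma_K:=\min\{n\geq1:H_n\geq K\},
\]
with $\max\emptyset:=-\infty$ and $\min\emptyset:=\infty$. We prove contradictory bounds on $P[\sigma_K<\infty]$.\medskip

\noindent
{\bf\boldmath$1^\circ$ Upper bound.} Restarting $j$ times from a maximizing site and then using Markov's inequality, we get
\[
P[\sigma_K\leq N]^j\leq P[\sigma_{jK}\leq jN]\leq e^{-jK}\sum_{n=1}^{jN}Z_n(1).
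\]
Take $j$-th roots, let $j\to\infty$, and then let $N\to\infty$. This yields
\begin{equation}\label{maxin}
P[\sigma_K<\infty]\leq e^{-K}\qquad(K>0).
\end{equation}

\noindent
{\bf\boldmath$2^\circ$ Weight below the level $K$.} Let $N$ be a large integer and put
\[
\eps:=\frac1{8d+8},\quad\beta:=1-\eps,\quad K:=\frac{d+1}{\eps}\log N,\quad K_0:=(2d+2)\log N.
\]
By (\ref{maxin}), $H:=\max_{n\leq N}H_n$ satisfies $E[e^{\beta H};H\geq K]\leq\eps^{-1}e^{-\eps K}$. Let $S_n$ be the set of $x\in\eta_n\cap\La_{v'N}$ with $\ell(x,n)\geq-K_0$. From (ii) and (\ref{far}) we obtain, for $1\leq n\leq N$,
\begin{equation}\label{weight}
E\Big[\sum_{x\in S_n}e^{\beta\ell(x,n)};\ \sigma_K>n\Big]\geq1-e^{-N}-|\La_{v'N}|\big(e^{-\beta K_0}+\eps^{-1}e^{-\eps K}\big)\geq\tfrac12
\end{equation}
when $N$ is large, because $e^{-\beta K_0}$ and $e^{-\eps K}$ are at most $N^{-d-1}$.\medskip

\noindent
{\bf\boldmath$3^\circ$ Lower bound.} Define $\eps'>0$ by $\eps'(K+K_0)=\frac14\log N$. It does not depend on $N$. By the maximality of $\ell$, there is a pair $(z,k)$ with $p_k(z)>e^{-(1+\eps')b}$, where $b:=\ell(z,k)$. Necessarily $b>0$. Fix an integer $r$ so large that with probability at least $c:=e^{-(1+\eps')b}$ there is a path from $(0,0)$ to $(z,k)$ inside $\La_r$. Put $J:=\lceil(K+K_0)/b\rceil$, so that $J=O(\log N)$.

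Condition on the process up to a time $n\leq N$, and assume that $\sigma_K>n$. For $x\in S_n$, let $E_x$ be the event that $\lceil(K-\ell(x,n))/b\rceil\leq J$ translates of this connection occur one after the other, starting at $(x,n)$. On $E_x$ we have $\sigma_K\leq n+Jk$. Since $\ell(x,n)\geq-K_0$ and $\eps K_0=\frac14\log N$, the probability of $E_x$ is at least
\[
c\,e^{-(1+\eps')(K-\ell(x,n))}\geq cN^{-1/2}e^{-K}e^{\beta\ell(x,n)}=:w_x.
\]
Note that $\sum_{x\in S_n}w_x\leq|\La_{v'N}|e^{-\eps K}\leq1$. For sites $x$ in the same residue class modulo $2Jr+1$, the events $E_x$ are independent. Choose the class with the largest sum of the $w_x$, and use that $1-e^{-w}\geq w/2$ on $[0,1]$. With (\ref{weight}), this gives
\[
P[n<\sigma_K\leq n+Jk]\geq\tfrac14c\,(2Jr+1)^{-d}N^{-1/2}e^{-K}.
\]
Summing over the multiples $n\leq N$ of $Jk$, we get $P[\sigma_K<\infty]\geq c'N^{1/2}(\log N)^{-d-1}e^{-K}$, with $c'>0$ independent of $N$. For large $N$, this contradicts (\ref{maxin}).\qed

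\section{A two-sided limit}\label{S:limit}

\subsection{Connections in a time window}

For $C,D\in\Pc_+$ and a time window $[0,L]$, put
\begin{equation}\label{exi}
\eta_u:=\{x:C\times\{0\}\leadsto(x,u)\},\quad\xi_u:=\{x:(x,u)\leadsto D\times\{L\}\},\quad I_u:=\eta_u\cap\xi_u.
\end{equation}
We write $P^{C,D}_L$ and $E^{C,D}_L$ to indicate the data. A {\em connection} is a path from $C\times\{0\}$ to $D\times\{L\}$. The sets $I_u$ are all nonempty if there is a connection, and all empty otherwise. A function on $\Pc\times\Pc$ is {\em local} if it depends on finitely many sites.

\begin{lemma}{\bf(Isolating a finite set)}\label{L:iso}
Let $L,k\geq1$.
\begin{itemize}
\item[{\bf(a)}] For finite nonempty $F,F'$ there is a $c>0$ such that
\[
P^{C,D}_L[I_0=F,\ I_L=F']\geq c\,\big(1-q_L(C,D)\big)\qquad(C\supset F,\ D\supset F').
\]
\item[{\bf(b)}] If $q_L(C,D)<1$, then a.s.\ all $I_u$ are finite. Otherwise, a.s.\ all $I_u$ are infinite.
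\item[{\bf(c)}] If $q_L(C,D-z)=1$, then $q_{L+k}(C,D)=1$.
\end{itemize}
\end{lemma}

\pf{} (a) Choose a finite $\De\supset F\cup F'$ inside which each site of $F$ can reach each site of $F'$. The following three events are independent.
\begin{itemize}
\item There is no connection inside $\Z^d\setminus\De$.
\item There are no arrows between $\De$ and its complement during $[0,L]$.
\item In $\De$, during the first third of the window, there are no arrows and exactly the sites outside $F$ have a recovery symbol. During the second third, each site of $F$ is joined to each site of $F'$ by a path inside $\De$. The last third is like the first, with $F'$ in place of $F$.
\end{itemize}
The first event has probability at least $1-q_L(C,D)$. The other two have positive probabilities that do not depend on $C,D$. Together they imply $I_0=F$ and $I_L=F'$.

(b) Almost surely, each finite set of sites is joined by paths in the window to only finitely many sites. So either all $I_u$ are finite or all are infinite, and the latter happens if and only if for every finite $\De$ there is a connection inside $\Z^d\setminus\De$. This is a tail event. If it has probability one, then $q_L=1$. If it has probability zero, then for some $\De$ the first event in the list has positive probability. Asking moreover that no arrow touches $\De$ and that all its sites recover, we get $q_L<1$.

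(c) By (b), a.s.\ there are infinitely many $x\in\eta_L$ with $x+z\in D$. Fix a large $r$. The events that $(x,L)\leadsto(x+z,L+k)$ inside $x+\La_r$ have the same positive probability, and they are independent for sites that are far apart. So a.s.\ one of them occurs.\qed

Since $q_L$ is an increasing limit of local functions, the sets $\Ki_{L,\eps}:=\{(C,D)\in\Pc_+^2:q_L(C,D)\leq1-\eps\}$ are closed in $\Pc_+^2$.

\begin{lemma}{\bf(Distant connections factor out)}\label{L:dec}
Let $F,F'$ be finite and let $h$ be local. For each $\eps>0$, the following functions of $(C,D)$ are continuous on $\Ki_{L,\eps}$:
\[
\frac{P^{C,D}_L[I_0=F,\ I_L=F']}{1-q_L(C,D)},\quad E^{C,D}_L\big[h(\eta_1,D)\,\big|\,I_0=\emptyset\big],\quad E^{C,D}_L\big[h(C,\xi_{L-1})\,\big|\,I_0=\emptyset\big].
\]
\end{lemma}

\pf{} Let $(C_n,D_n)\to(C,D)$ in $\Ki_{L,\eps}$, and use the same $\omega$ for all $n$. For fixed finite $\De$, with probability tending to one, the paths from $C_n\cap\De$ to $D_n$ are the same as those from $C\cap\De$ to $D$. By Lemma~\ref{L:iso}~(b), we can therefore choose finite sets $\De_n\uparrow\Z^d$ so slowly that, with probability tending to one, the paths from $C_n\cap\De_n$ to $D_n$ are exactly the paths from $C$ to $D$.

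Let $\Ni_n$ be the event that there is no path from $C_n\setminus\De_n$ to $D_n$. Then $P(\Ni_n)\geq\eps$. For fixed finite $\De$, the probability that a path starting outside $\De_n$ visits $\De$ tends to zero. So up to a vanishing error, $\Ni_n$ depends only on $\omega$ outside $\De$. It follows that $P(\Ni_n\cap E)-P(\Ni_n)P(E)\to0$ for each event $E$ that depends on finitely many sites, and by approximation for each event $E$. Hence
\[
P^{C_n,D_n}_L[I_0=F,\ I_L=F']=P(\Ni_n)\,P^{C,D}_L[I_0=F,\ I_L=F']+o(1).
\]
This includes the case $F=F'=\emptyset$, so the factor $P(\Ni_n)$ cancels in the first quotient. The other two functions are treated in the same way, since the values of $h$ for $(C_n,D_n)$ and for $(C,D)$ agree with probability tending to one.\qed

\subsection{Typical windows}

For the rest of Section~\ref{S:limit}, fix $A,B_n,t_n$ satisfying (\ref{subexp}), and put $\phi_n:=q_{t_n}(A,B_n)$. Write $P_n:=P^{A,B_n}_{t_n}$, with expectation $E_n$, and let $\hat P_n$ be $P_n$ conditioned on the existence of a connection. From now on $L$ is an integer. The average over windows $[u,u+L]$ is denoted by
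\[
\av_u:=\frac1{t_n}\sum_{u=0}^{\lfloor t_n\rfloor-L}.
\]
Given $\omega$ outside $[u,u+L]$, a connection exists with probability $q_L(\eta_u,\xi_{u+L})$. In particular,
\begin{equation}\label{Eq}
E_n[q_L(\eta_u,\xi_{u+L})]=\phi_n.
\end{equation}
For $0<\eps<1$, put $V^\eps_L:=\{z:p_L(z)\geq e^{-\eps L}\}$. By (\ref{speed}), $V^\eps_L\subset\La_{vL}$. We write $F'-F:=\{y-x:x\in F,\ y\in F'\}$.

\begin{lemma}{\bf(Typical windows)}\label{L:typ}
{\bf(a)} With $\hat P_n$-probability tending to one, each connection has length at most $vt_n$. On this event, each connection has length more than $r$ in at most $Lvt_n/r$ of the windows $[u,u+L]$.

\noindent{\bf(b)} For each $0<\eps<1$,
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\ \av_u\hat P_n\big[(I_{u+L}-I_u)\cap V^\eps_L=\emptyset\big]=0.
\]
\end{lemma}

\pf{} Part (a) follows from (\ref{speed}), since $|A|e^{-t_n}=o(\phi_n)$. For (b), note that
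\[
b_L:=\sum_{z\notin V^\eps_L}p_L(z)\leq(2vL+1)^de^{-\eps L}+e^{-L}.
\]
Given $\kappa>0$, we therefore have $2(1\vee\pi_L)b_L^\kappa\leq e^{-1}$ for all large $L$. Fix $0\leq i<L$ and consider the $j:=\lfloor(t_n-i)/L\rfloor$ consecutive windows with $u\equiv i$ modulo $L$. Sum over the possible positions of a path at their endpoints. By independence, the probability that some path from $A$ has an increment outside $V^\eps_L$ in at least $\kappa j$ of these windows is at most
\[
|A|\,\pi_i\,2^j(1\vee\pi_L)^jb_L^{\kappa j}\leq|A|\,\pi_i\,e^{-j}=o(\phi_n).
\]
Taking the union over $i$, we see that the upper limit in (b) is at most $\kappa$.\qed

\subsection{Two-sided laws}

Let $\min F$ denote the lexicographically smallest element of a finite nonempty set $F$. Functions on $\Pc_+^2$ are taken to be zero when an argument is empty.

\begin{definition}\label{D:two}\rm{\bf(Two-sided laws)}
A {\em two-sided law} is a sequence $m=(m_L)_{L\geq1}$ of $\sigma$-finite measures on $\Pc_+^2$, invariant under simultaneous translations of both sets, such that:
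\begin{itemize}
\item[(i)] For all measurable $h\geq0$,
\[
m_L(h)=\int m_{L+1}(\di C,\di D)\,E^{C,D}_{L+1}[h(\eta_1,D)]=\int m_{L+1}(\di C,\di D)\,E^{C,D}_{L+1}[h(C,\xi_L)].
\]
\item[(ii)] $q_L<1$ holds $m_L$-a.e.
\item[(iii)] $\int m_1(\di C,\di D)\,P^{C,D}_1[\min I_0=0]<\infty$.
\end{itemize}
We call $m$ {\em cost-free} if for each $0<\eps<1$,
\begin{equation}\label{free}
\lim_{L\to\infty}\int m_L(\di C,\di D)\,P^{C,D}_L\big[\min I_0=0,\ (I_L-I_0)\cap V^\eps_L=\emptyset\big]=0.
\end{equation}
\end{definition}
We allow $m=0$. Define measures $\mu_{n,L}$ on the locally compact space $\Pc_+^2$ by
\begin{equation}\label{mudef}
\mu_{n,L}(h):=\frac1{\phi_n}\,\av_u\sum_{z\in\Z^d}E_n\Big[\big(1-q_L(\eta_u,\xi_{u+L})\big)\,h(\eta_u-z,\xi_{u+L}-z)\Big].
\end{equation}
The factor $1-q_L$ may be replaced by the indicator of the event that there is no connection.

\begin{proposition}{\bf(The limit)}\label{P:limit}
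Along a subsequence, $\mu_{n,L}$ converges vaguely, for each $L$, to a locally finite measure $\mu_L$ concentrated on $\{q_L<1\}$. The measures $m_L:=(1-q_L)^{-1}\mu_L$ form a cost-free two-sided law.
\end{proposition}

\pf{} {\bf\boldmath$1^\circ$ Compactness.} The compact open sets $U_{x,y}:=\{(C,D):x\in C,\ y\in D\}$ cover $\Pc_+^2$. Fix $x,y,L$, and let $N(C,D)$ be the number of $z$ with $x+z\in C$ and $y+z\in D$. Each such $z$ gives a fixed positive chance of a connection inside a box of fixed size around $z$. A fixed fraction of these boxes is disjoint, so $1-q_L\leq e^{-cN}$ for some $c>0$. Therefore
\[
(1-q_L)N\leq c^{-1}\chi(q_L)\,q_L,\qquad\mbox{where}\quad\chi(q):=\frac{1-q}{q}\log\frac1{1-q}.
\]
We have $\chi\leq1$, and $\chi(q)\to0$ as $q\uparrow1$. By (\ref{Eq}), each $u$ contributes at most $1/(ct_n)$ to $\mu_{n,L}(U_{x,y})$, and
\begin{equation}\label{tight}
\lim_{\eps\to0}\sup_n\mu_{n,L}(U_{x,y}\setminus\Ki_{L,\eps})=0.
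\end{equation}
So vague limits $\mu_L$ exist along a subsequence. They are translation invariant, and they do not charge $\{q_L=1\}$ because the sets in (\ref{tight}) are open. By (\ref{tight}) and Tietze's theorem,
\begin{equation}\label{conv}
\mu_{n,L}(h1_U)\to\mu_L(h1_U)
\end{equation}
whenever $U$ is compact and open and $h$ is bounded and continuous on each $\Ki_{L,\eps}$.\medskip

\noindent
{\bf\boldmath$2^\circ$ Finite mass and zero cost.} Apply (\ref{conv}) to truncations of the first function in Lemma~\ref{L:dec}. For finite nonempty $F,F'$ this gives
\[
\int m_L(\di C,\di D)\,P^{C,D}_L[I_0=F,\ I_L=F']\leq\liminf_{n\to\infty}\,\av_u\hat P_n\big[(I_u,I_{u+L})\mbox{ is a translate of }(F,F')\big].
\]
Summing over all pairs with $\min F=0$ and using Fatou's lemma, we get (iii). Summing only over those with $(F'-F)\cap V^\eps_L=\emptyset$ and using Lemma~\ref{L:typ}~(b), we get (\ref{free}).\medskip

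\noindent
{\bf\boldmath$3^\circ$ Consistency.} Let $0\leq h\leq1$ be local and zero outside $U_{x,y}$. Put
\[
\tilde h(C,D):=E^{C,D}_{L+1}[h(\eta_1,D)\,|\,I_0=\emptyset].
\]
The sums defining $\mu_{n,L}(h)$ and $\mu_{n,L+1}(\tilde h)$ differ by a single value of $u$, so their difference is $O(1/t_n)$. The set $U_r:=\{(C,D):C\cap(x+\La_r)\neq\emptyset,\ y\in D\}$ is compact and open, so (\ref{conv}) applies to $\tilde h1_{U_r}$ by Lemma~\ref{L:dec}.

To bound the remainder, apply Lemma~\ref{L:iso}~(a) in the window $[u+1,u+L+1]$, with $F=\{x+z\}$ and $F'=\{y+z\}$. The resulting events are disjoint for different $z$. Hence, for some $c'>0$ not depending on $r$,
\[
\mu_{n,L+1}\big(\tilde h\,(1-1_{U_r})\big)\leq\frac1{c'}\,\av_u\hat P_n\big[I_{u+1}\mbox{ is a single site at distance $>r$ from }\eta_u\big].
\]
On the last event, {\em every} connection has length more than $r$ during $[u,u+1]$. By Lemma~\ref{L:typ}~(a), the right-hand side is at most $v/(c'r)+o(1)$. Letting $n\to\infty$ and then $r\to\infty$, we conclude that $\mu_L(h)=\mu_{L+1}(\tilde h)$. This extends to all measurable $h\geq0$.

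We have proved the first identity in (i) for functions of the form $(1-q_L)h$, that is, for all functions that vanish on $\{q_L=1\}$. Neither side charges this set, since by Lemma~\ref{L:iso}~(b), $q_{L+1}(C,D)<1$ implies $q_L(\eta_1,D)<1$ a.s. The second identity is proved in the same way, with the long stretch of path now lying in $[u+L,u+L+1]$.\qed

\section{Rigidity of two-sided laws}\label{S:rigid}

\subsection{The stationary process}

Let $m$ be a two-sided law. For integers $s<t$, give $(\eta_s,\xi_t)$ the distribution $m_{t-s}$, take an independent graphical representation on $[s,t]$, define $\eta_j,\xi_j,I_j$ for $s\leq j\leq t$ as in (\ref{exi}), and restrict to the event that there is a connection. By (i), these measures are consistent as the window grows. By (ii) and Lemma~\ref{L:iso}~(b), the $I_j$ are finite. By (iii), the restrictions to $\{\min I_0=0\}$ are finite measures. Kolmogorov's theorem extends them to a finite measure $Q$ on configurations
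\[
X=\big(\omega,(\eta_j,\xi_j)_{j\in\Z}\big).
\]
Let $M$ be the sum of all spatial translates of $Q$. Its marginals are the measures we started with, so $M$ is invariant under $\Z^d\times\Z$. It has the following {\em resampling property}. Given $(\eta_j)_{j\leq s}$, $(\xi_j)_{j\geq t}$, and $\omega$ outside $[s,t]$, the restriction of $\omega$ to $[s,t]$ is a graphical representation conditioned on $\eta_s\times\{s\}\leadsto\xi_t\times\{t\}$.

We will often use the following form of the mass transport principle. Let a measure and a function $\Phi\geq0$ be invariant under spatial translations. Then the integral of $w\Phi$ is the same for all functions $w\geq0$ whose spatial translates sum to one. (Given two such functions, multiply one by the sum of the translates of the other and change variables.) Examples are $1_{\{\min I_j=0\}}$ and $w_L(\eta_0,\xi_L)$, where
\[
w_L(C,D):=P^{C,D}_L[\min I_0=0\,|\,I_0\neq\emptyset].
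\]
It follows that $Q$ is invariant under the map $S$ that moves the point $(\min I_1,1)$ to the origin. It also follows that if $\Phi\geq0$ is translation invariant and depends only on the window $[0,L]$, then
\begin{equation}\label{Qm}
Q(\Phi)=\int m_L(\di C,\di D)\,w_L(C,D)\,q_L(C,D)\,E^{C,D}_L[\Phi\,|\,I_0\neq\emptyset].
\end{equation}

\begin{lemma}{\bf(One end in each direction)}\label{L:end}
For $Q$-a.e.\ $X$, each $j$, and each finite nonempty $F\subset\xi_j$,
\[
\{y\in\xi_i:F\times\{j\}\leadsto(y,i)\}=I_i\qquad\mbox{for all large }i.
\]
The analogous statement holds for the ancestors of finite nonempty subsets of $\eta_j$ as $i\to-\infty$. In particular,
\begin{equation}\label{gen}
\xi_j=\bigcup_{i>j}\{x:(x,j)\leadsto I_i\times\{i\}\},\qquad\eta_j=\bigcup_{i<j}\{x:I_i\times\{i\}\leadsto(x,j)\}.
\end{equation}
\end{lemma}

\pf{} We may take $j=1$. For finite nonempty $F$, put $F_i:=\{y\in\xi_i:F\times\{1\}\leadsto(y,i)\}$. If $F\subset\xi_1$, then all $F_i$ are nonempty. Let $E_F$ be the event that $F\subset\xi_1$ and $|F_i|>1$ for all $i\geq1$. It depends only on $\xi$ and $\omega$ from time $1$ on.

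Suppose that $M(E_F)>0$, and resample the window $[0,1]$. By Lemma~\ref{L:iso}~(a) and (ii), with positive conditional probability $|I_0|=1$ and $I_1=F$. Then $I_i=F_i$ for all $i\geq1$. Hence
\[
Q\big[|I_0|=1,\ |I_i|>1\ \forall i\geq1\big]>0,
\]
which contradicts Poincar\'e recurrence for $S$. So a.e.\ none of the events $E_F$ occurs.

Apply this to $F\cup I_1$. At some time $i$, the nonempty sets $F_i$ and $I_i$ have a union that is a single site. From then on they are equal. The proof for the past is symmetric.\qed

By (\ref{gen}), $X$ is a function of $Y:=(\omega,(I_j)_{j\in\Z})$, and this function is the same for all two-sided laws. Let $\gamma=\gamma_Y$ be the ergodic component of $Y$ under $S$. This is the probability measure that is determined by the limits of the averages $n^{-1}\sum_{j=0}^{n-1}1_E(S^jY)$, where $E$ runs through a countable generating algebra of events that depend on bounded time intervals. For every finite $S$-invariant measure, $\gamma$ is a version of the conditional law given the invariant $\sigma$-field. Such a measure is therefore determined by the distribution of $\gamma$. Note that $\gamma_Y=\gamma_{Y'}$ if $Y$ and a space-time translate of $Y'$ agree from some time on.

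\subsection{Translating the future}

\begin{lemma}{\bf(Surgery preserves ergodic components)}\label{L:surg}
Let $m,m'$ be two-sided laws, with associated measures $Q,Q'$. Let $L,L'\geq1$ and $z\in\Z^d$. Assume that for all $j\geq0$, $m'_{L'+j}$ is the image of $m_{L+j}$ under $(C,D)\mapsto(C,D+z)$. Then
\[
Q'=\gamma(R)\,Q,\qquad\mbox{where}\quad R:=\frac{q_{L'}(\eta_0,\xi_L+z)}{q_L(\eta_0,\xi_L)}.
\]
\end{lemma}

\pf{} Given $X$, construct $X'$ as follows. Keep $\eta$ and $\omega$ up to time $0$. Translate $\xi$ and $\omega$ from time $L$ on by the vector $(z,L'-L)$. Fill the window $[0,L']$ with a new graphical representation, conditioned to connect $\eta_0$ to $\xi_L+z$.

Let $X$ have distribution $R\cdot M$. Once $\omega$ on $[0,L]$ is integrated out, the remaining data carry the weight $q_L(\eta_0,\xi_L)$ under $M$, and the factor $R$ changes this into $q_{L'}(\eta_0,\xi_L+z)$. Comparing marginals on large windows, we see that $X'$ has distribution $M'$. Now apply mass transport to the pair $(X,X')$. It shows that if $X$ has distribution $R\cdot Q$, then $X'$, recentered at $\min I'_0$, has distribution $Q'$.

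The set $I'_{L'}-z$ is a finite nonempty subset of $\xi_L$. By Lemma~\ref{L:end}, $Y$ and a translate of $Y'$ agree from some time on, so $\gamma_{Y'}=\gamma_Y$. Hence $\gamma$ has the same distribution under $Q'$ as under $R\cdot Q$, and therefore as under $\gamma(R)\,Q$. Both $Q'$ and $\gamma(R)\,Q$ are $S$-invariant, so they are equal.\qed

\begin{proposition}{\bf(Rigidity)}\label{P:rigid}
Let $m$ be a cost-free two-sided law.

\noindent{\bf(a)} The measure $m_L$ does not depend on $L$ and is invariant under $(C,D)\mapsto(C,D+z)$ for all $z$.

\noindent{\bf(b)} For $z\in\Z^d$ and $k\in\{-1,0,1\}$,
\begin{equation}\label{flat}
\lim_{L\to\infty}\int m_L(\di C,\di D)\,w_L(C,D)\,\big|q_{L+k}(C,D+z)-q_L(C,D)\big|=0.
\end{equation}
\end{proposition}

\pf{} (a) For $g=(z,k)$ with $k\geq1$, let $m^g_L$ be the image of $m_{L+k}$ under $(C,D)\mapsto(C,D-z)$. Put
\[
R_g:=\frac{q_1(\eta_0,\xi_{k+1}-z)}{q_{k+1}(\eta_0,\xi_{k+1})}.
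\]
By (\ref{mult}), $0<R_g\leq1/p_k(z)$. The sequence $m^g$ is again a two-sided law. Indeed, (i) is clear, (ii) follows from Lemma~\ref{L:iso}~(c), and by mass transport the integral in (iii) equals $Q(R_g)<\infty$. Lemma~\ref{L:surg} gives $Q^g=\gamma(R_g)\,Q$.

Since $(m^g)^{g'}=m^{g+g'}$, a second application of the lemma yields
\[
\gamma(R_{g+g'})=\gamma(R_g)\,\gamma(R_{g'})\qquad Q\mbox{-a.e.}
\]
So for a.e.\ $\gamma$ there is a linear function $\ell$, depending on $\gamma$, such that $\gamma(R_g)=e^{\ell(g)}$ for all $g$. It satisfies condition (i) of Proposition~\ref{P:lin}, because $R_g\leq1/p_k(z)$.

We check condition (ii). If $z\in I_L-I_0$ with $L\geq2$, then $\eta_0$ meets $\xi_L-z$, so $R_{(z,L-1)}\geq p_1(0)$. Therefore
\[
\sum_{z\in V^\eps_L}e^{\ell(z,L-1)}\geq p_1(0)\,\gamma\big[(I_L-I_0)\cap V^\eps_L\neq\emptyset\big].
\]
By (\ref{free}) and Fatou's lemma, for a.e.\ $\gamma$ and each rational $\eps$, the last probability exceeds $1/2$ for infinitely many $L$. Since $V^\eps_L\subset\La_{vL}$, for these $L$ there is a $z$ with $p_L(z)\geq e^{-\eps L}$ and $e^{\ell(z,L)}\geq cL^{-d}$, where $c>0$ does not depend on $L$. It follows that $\limsup_LZ_L(\beta)^{1/L}\geq1$ for each $\beta>0$. By (\ref{mult}), $Z_n(\beta)$ is submultiplicative in $n$, so $Z_n(\beta)\geq1$ for all $n$.

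Proposition~\ref{P:lin} now shows that $\ell=0$. Thus $Q^g=Q$ and $M^g=M$. The distribution of $(\eta_0,\xi_L)$ under $M$ is $q_Lm_L$, and $q_L>0$. Hence $m^g=m$ for all $g$, which proves (a).

(b) Put $R:=q_{2+k}(\eta_0,\xi_2+z)/q_2(\eta_0,\xi_2)$. By (a), Lemma~\ref{L:surg} applies with $m'=m$, so $\gamma(R)=1$ a.e. By the ergodic theorem,
\[
\ov R_L:=\frac1{L-1}\sum_{j=0}^{L-2}\frac{q_{2+k}(\eta_j,\xi_{j+2}+z)}{q_2(\eta_j,\xi_{j+2})}\longrightarrow1\qquad\mbox{in }L^1(Q).
\]
In the $j$-th term, integrating out the window $[j,j+2]$ over the event $\{I_0\neq\emptyset\}$ cancels the denominator. What remains is $E^{C,D}_L[q_{2+k}(\eta_j,\xi_{j+2}+z)]=q_{L+k}(C,D+z)$. Hence
\[
E^{C,D}_L\big[\ov R_L\,\big|\,I_0\neq\emptyset\big]=\frac{q_{L+k}(C,D+z)}{q_L(C,D)}.
\]
By (\ref{Qm}) and Jensen's inequality, the integral in (\ref{flat}) is at most $Q(|\ov R_L-1|)$.\qed

\section{Proof of the ratio limit theorem}\label{S:ratio}

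\begin{lemma}{\bf(Upper bound)}\label{L:upper}
Under {\rm(\ref{subexp})}, for all $z\in\Z^d$ and $s\in\R$,
\[
\limsup_{n\to\infty}\frac{q_{t_n+s}(A,B_n+z)}{q_{t_n}(A,B_n)}\leq1.
\]
\end{lemma}

\pf{} A change of the unit of time preserves our assumptions, so we may take $s=k\in\{-1,0,1\}$. Put $\phi'_n:=q_{t_n+k}(A,B_n+z)$, and suppose that $\phi'_n/\phi_n\to\Gamma\in(1,\infty]$ along a subsequence. Then the data $A$, $B_n+z$, $t_n+k$ also satisfy (\ref{subexp}). Pass to a further subsequence along which Proposition~\ref{P:limit} holds for the original data.

Fix $0<\eps<\frac12$ and integers $L\geq2$, $r$ and $N$. Partition $\Z^d$ into cubes of side $N$, with a uniformly distributed offset that is independent of everything else. Let $\langle\,\cdot\,\rangle$ denote the average over this offset. For a cube $\De$ and a pair $(C,D)$, define:
\begin{itemize}
\item $q_\De$, the probability of a path inside $\De$ from $C\times\{0\}$ to $D\times\{L\}$;
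\item $q'_\De$, the probability of a path inside $\De$, of length at most $r$, from $C\times\{0\}$ to $(D+z)\times\{L+k\}$.
\end{itemize}
Put $h_\De:=(q'_\De-q_\De)^+$ and $q':=1-\prod_\De(1-q'_\De)$.\medskip

\noindent
{\bf\boldmath$1^\circ$ Comparison cube by cube.} Different cubes are independent, so $q_L\geq1-\prod_\De(1-q_\De)$, and hence $q'-q_L\leq\sum_\De h_\De$. If $q_L>1-\eps$, then $q'-q_L\leq2\eps q_L$. So in all cases,
\begin{equation}\label{cube}
q'\leq(1+2\eps)\,q_L+\eps^{-1}(1-q_L)\sum_\De h_\De.
\end{equation}
We evaluate (\ref{cube}) at $(\eta_u,\xi_{u+L})$. The pair $(\eta_u,\xi_{u+L}+z)$ has the law of the boundary data of the window $[u,u+L+k]$ in the translated problem. A given path of length at most $r$ fails to lie inside a single cube with probability at most $dr/N$. So Lemma~\ref{L:typ}~(a), applied to one connection in the translated problem, gives
\[
\av_uE_n\big[\langle q'\rangle(\eta_u,\xi_{u+L})\big]\geq\phi'_n\Big(1-\frac{(L+1)v}r-\frac{dr}N-o(1)\Big).
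\]
Fix a cube $\De_0$ of side $N$. Then $\langle\sum_\De h_\De\rangle=N^{-d}\sum_yh_{\De_0+y}$. The function $h_{\De_0}$ is local and has compact support in $\Pc_+^2$. Divide by $\phi_n$, use (\ref{Eq}) and (\ref{mudef}), and let $n\to\infty$. For $r,N$ such that the bracket below is positive, we obtain
\begin{equation}\label{Gam}
\Gamma\Big(1-\frac{(L+1)v}r-\frac{dr}N\Big)\leq1+2\eps+\eps^{-1}N^{-d}\mu_L(h_{\De_0}).
\end{equation}

\noindent
{\bf\boldmath$2^\circ$ Large cubes.} Since $\mu_L$ is translation invariant and the translates of $w_L$ sum to one,
\[
N^{-d}\mu_L(h_{\De_0})=\mu_L\Big(w_L\Big\langle\sum_\De h_\De\Big\rangle\Big).
\]
Let $\kappa(C,D)$ be the number of pairs $(x,y)\in C\times(D+z)$ with $|x-y|\leq r$. A cube with $h_\De>0$ contains such a pair, so $\sum_\De h_\De\leq\kappa$. By mass transport,
\[
\mu_L(w_L\kappa)=\sum_{|y|\leq r}\mu_L(U_{0,y-z})<\infty.
\]
Fix $(C,D)$ with $\kappa<\infty$. As $N\to\infty$, with probability tending to one, the cube that contains the origin contains all these pairs, as well as any given finite set. For this cube, $q'_\De\leq q_{L+k}(C,D+z)$, and $q_\De$ tends to $q_L(C,D)$. The other cubes contribute nothing. By the reverse Fatou lemma and the bound $\mu_L\leq m_L$,
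\[
\limsup_{N\to\infty}N^{-d}\mu_L(h_{\De_0})\leq\int m_L(\di C,\di D)\,w_L(C,D)\,\big(q_{L+k}(C,D+z)-q_L(C,D)\big)^+.
\]
The right-hand side does not depend on $r$, and by Proposition~\ref{P:rigid}~(b) it tends to zero as $L\to\infty$. Letting $N\to\infty$, $r\to\infty$, $L\to\infty$ and $\eps\to0$ in (\ref{Gam}), in this order, we get $\Gamma\leq1$. This is a contradiction.\qed

\pf{ of Theorem~\ref{T:ratio}} It suffices to show that the data $A$, $B_n+z$, $t_n+s$ again satisfy (\ref{subexp}). Lemma~\ref{L:upper}, applied to these data with the translation $(-z,-s)$, then gives the missing lower bound.

Fix an integer $L>|s|$ and put $r:=2Lv$. By Lemma~\ref{L:typ}~(a), there is a $c>0$ such that for each large $n$ one can find $u$ and $y\in\La_r$ with
\[
P_n\big[\eta_u\cap(\xi_{u+L}-y)\neq\emptyset\big]\geq c\,\phi_n.
\]
Since $\eta_u$ and $\xi_{u+L}$ are independent, the left-hand side equals $q_{t_n-L}(A,B_n-y)$. By (\ref{mult}),
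\[
q_{t_n+s}(A,B_n+z)\geq c\,\phi_n\min_{y\in\La_r}p_{L+s}(y+z),
\]
which proves the claim.\qed

\end{document}
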